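# Dimension and non-vanishing for Scholze's mod $p$ Jacquet–Langlands functor

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $F$ be any $p$-adic field. We prove the conjecture of Hansen and Mann that Scholze's functor for $\mathrm{GL}_n(F)$ does not increase Gelfand–Kirillov dimension, and we determine the functor in top degree. For $\mathrm{GL}_2(F)$ with $p$ odd, we prove that it is exact modulo finite-dimensional representations and preserves Gelfand–Kirillov dimension. In particular it kills no irreducible admissible representation. The proofs are local.

## 1. Introduction

Let $F/\mathbb Q_p$ be finite, $n\ge2$, $d=n-1$, $G=\mathrm{GL}_n(F)$ and $C=\mathbb C_p$. Let $D$ be the central division algebra over $F$ of invariant $1/n$. Representations are smooth and over $\mathbb F_p$; this includes coefficients in any finite extension of $\mathbb F_p$.

To an admissible representation $\pi$ of $G$, Scholze [S2] attaches an étale sheaf $\mathcal F_\pi$ on $X=\mathbb P^d_C$ and admissible $D^\times$-representations
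$$\mathcal J^i(\pi)=H^i(X,\mathcal F_\pi),\qquad 0\le i\le 2d .$$
This is the candidate for the mod $p$ Jacquet–Langlands correspondence. Three basic questions are whether it is non-zero, how large it is, and in which degrees it lives.

Write $\operatorname{Dim}$ for Gelfand–Kirillov dimension, with $\operatorname{Dim}\pi=0$ exactly when $\pi$ is finite-dimensional. Let $\mathrm{Adm}^0(G)$ be the category of admissible representations on which some open subgroup of the centre acts trivially. It contains all admissible representations that are irreducible or have a central character.

### Previous results

* **Size.** Hansen and Mann proved $\operatorname{Dim}\mathcal J^i(\pi)\le\operatorname{Dim}\pi+2n-2$ and conjectured that the term $2n-2$ can be removed [HM, Thm. 1.5]. Their lower bound [HM, Thm. 1.6] also loses $2n-2$, and assumes that $\pi$ is Cohen–Macaulay and is not killed by the functor.
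* **Vanishing.** Ludwig [Lu] and Johansson–Ludwig [JL] proved vanishing above degree $d$ for representations induced from the parabolic of type $(n-1,1)$. Yi [Yi] treated the other parabolics, and proved $\mathcal J^{2d}(\pi)=0$ for infinite-dimensional irreducible non-supersingular $\pi$. Hu and Wang [HW] proved $\mathcal J^2(\pi)=0$ for generic supersingular representations of $\mathrm{GL}_2(\mathbb Q_p)$.
* **Non-vanishing.** For $\mathrm{GL}_2(\mathbb Q_p)$, non-vanishing and dimension results were obtained by global methods [Pa, HW, DPS]. For unramified $F$, the dimensions of generic Hecke eigenspaces are known for both $\mathrm{GL}_2(F)$ and $D^\times$; see [DL]. For general $F$, non-vanishing was conjectural even for principal series of $\mathrm{GL}_2(F)$ [HM, after Thm. 1.7].

### New results

**Theorem A.** *For all $n$, $F$ and $p$, every admissible $\pi$ and every $i$,*
$$\operatorname{Dim}\mathcal J^i(\pi)\le\operatorname{Dim}\pi .$$

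**Theorem B.** *For all $n$, $F$ and $p$ and every $\pi\in\mathrm{Adm}^0(G)$, there is a natural isomorphism $\mathcal J^{2d}(\pi)\cong\pi_{\mathrm{SL}_n(F)}(-d)$. In particular $\mathcal J^{2d}$ vanishes on every infinite-dimensional irreducible admissible representation.*

**Theorem C.** *Let $n=2$, with $F$ arbitrary.*

1. *On $\mathrm{Adm}^0(G)$, the functor $\mathcal J^1$ is exact modulo finite-dimensional representations. If $\pi$ is irreducible and infinite-dimensional, then $\mathcal J^i(\pi)=0$ for $i\ne1$.*
2. *$\mathcal J^1$ of every principal series is infinite-dimensional.*
3. *If $p>2$, then for every $\pi\in\mathrm{Adm}^0(G)$,*
$$\operatorname{Dim}\mathcal J^1(\pi)=\operatorname{Dim}\pi .$$

Theorems A and C(2) prove the two conjectures of Hansen and Mann just mentioned. Theorem C(3) includes all supersingular representations, which are not classified when $F\neq\mathbb Q_p$.

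Parts (1) and (3) also compare Hecke eigenspaces, with no genericity or ramification hypothesis. If $p>2$ and a commutative Noetherian ring acts on $\pi\in\mathrm{Adm}^0(G)$, then $\pi[I]$ and $\mathcal J^1(\pi)[I]$ have the same Gelfand–Kirillov dimension for every ideal $I$.

We do not prove a lower bound for $n\geq3$, nor supersingular non-vanishing for $p=2$.

### Method

Theorem A is a quantitative form of Scholze's Cartan–Serre argument [S1, S2]. It has two new ingredients. The first is a finiteness theorem that is nearly linear in the rank of a local system (Proposition 4.4). The second says that cohomology at level $p^m$ for $D^\times$ comes from a subspace of $\pi$ of dimension $O(p^{m\operatorname{Dim}\pi})$ (Proposition 5.2). It is a quantitative mod $p$ relative of the comparison of locally analytic vectors due to Pan and to Dospinescu–Rodríguez Camargo [DR].

That Theorem A controls the top degree was observed in [HM].

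For supersingular non-vanishing we use the unit and counit of a Hecke operator, as in the $\ell$-adic theory of [FS]. A connectedness argument replaces the base change theorems that fail for $p$-torsion coefficients.

## 2. Results used

We work with diamonds over $C$ and suppress Tate twists.

**(I1) The two towers** ([SW], [JL, §4.1 and Appendix]). The infinite-level Lubin–Tate space $\mathcal M$ parametrizes modifications $\mathcal O^n\hookrightarrow\mathcal O(1/n)$ of length one at the point $\infty$ of the Fargues–Fontaine curve. It is a $G$-torsor over $X$ and a $D^\times$-torsor over Drinfeld's space $\Omega\subset\mathbb P^d_C$. The sheaf $\mathcal F_\pi$ is associated with the first torsor.

The quotient of $\mathcal M$ by a compact open subgroup of $G$, respectively $D^\times$, is a rigid space étale over $X$, respectively $\Omega$. For $K=\mathrm{GL}_n(\mathcal O_F)$, the map $\mathcal M/K\to X$ is partially proper and has local sections. The determinant map $\mathcal M\to\underline{F^\times}$ reduces the two torsors to $\mathrm{SL}_n(F)$ and to $D^1=\ker(\mathrm{Nrd})$.

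**(I2) Scholze's theorems** ([S2, Thms. 1.1, 3.2, Prop. 4.7]). For admissible $\pi$, the representation $\mathcal J^i(\pi)$ is admissible, vanishes for $i>2d$, and is unchanged on enlarging $C$. The map
$$\mathcal J^i(\pi)\otimes\mathcal O_C/p\to H^i(X,\mathcal F_\pi\otimes\mathcal O^+/p)$$
is an almost isomorphism. Moreover $\mathcal J^0(\pi)=\pi^{\mathrm{SL}_n(F)}$, and $D^1$ acts trivially on it.

**(I3) Duality.** Let $\mathcal S$ be Kohlhaase's derived smooth dual [Ko], so that $\mathcal S^0$ is the smooth dual. It preserves admissibility. If $\delta=\operatorname{Dim}\pi$, Auslander regularity of Iwasawa algebras gives
$$\operatorname{Dim}\mathcal S^j\pi\le j,\qquad \operatorname{Dim}\mathcal S^\delta\pi=\delta,\qquad \mathcal S^j\pi=0\ \ (j>\delta).$$
For $\mathcal J(\pi)=R\Gamma(X,\mathcal F_\pi)$, Hansen and Mann prove $\mathcal S\mathcal J\pi\cong\mathcal J\mathcal S\pi[2d]$ [HM, Thm. 1.2].

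**(I4) Limits and base change** ([S3, Prop. 11.23, Cor. 16.10]). Qcqs étale objects, and maps between them, over a cofiltered limit of spatial diamonds descend to a finite stage. Derived direct image along a qcqs map of locally spatial diamonds commutes with quasi-pro-étale base change, also for $p$-torsion sheaves. In particular, its stalks are the cohomology of the fibres.

## 3. Growth estimates

Let $H$ be a uniform pro-$p$ group of dimension $r$. Put $H_m=H^{p^m}$ and $\Lambda=\mathbb F_p[[H]]$, with maximal ideal $\mathfrak m$. Then $\operatorname{gr}\Lambda=\mathbb F_p[x_1,\dots,x_r]$ [DDMS, Thm. 7.24], and $\operatorname{Dim}\pi$ is the Krull dimension of $\operatorname{gr}\pi^\vee$. Write $\pi[N]$ for the subspace of $\pi$ killed by $\mathfrak m^N$.

The Koszul resolution of $\mathbb F_p$ lifts to a filtered free resolution $P_\bullet$ over $\Lambda$. Hence, for a smooth $\mathbb F_p[H]$-module $M$, the group $H^i(H,M)$ is a functorial subquotient of $M^{\binom ri}$. The same holds for every $H_m$.

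Estimates of the following kind go back to M. Harris. We include a proof.

**Lemma 3.1.** *Let $\pi\neq0$ be an admissible $H$-representation and $\delta=\operatorname{Dim}\pi$.*

(a) *$\dim\pi[N]\asymp N^\delta$, and $\pi[p^m]\subset\pi^{H_m}\subset\pi[rp^m]$.*

(b) *$\dim H^i(H_m,\pi)=O(p^{m\delta})$ for every $i$.*

(c) *There is $c$ such that $H^i(H,\pi/\pi[N])\to H^i(H,\pi/\pi[N+c])$ is zero for all $i,N\ge0$.*

*Proof.* Put $M=\pi^\vee$ and $q=p^m$. The ring $\operatorname{gr}\mathbb F_p[H/H_m]$ is a quotient of $\operatorname{gr}\Lambda/(x_1^q,\dots,x_r^q)$ of the same dimension, so the two are equal. This and the Hilbert polynomial give (a).

(b) The dual of $H^i(H_m,\pi)$ is $\operatorname{Tor}^\Lambda_i(\mathbb F_p[H/H_m],M)$. A filtered free resolution of $M$ bounds its dimension by that of the Koszul homology $H_i(x_1^q,\dots,x_r^q;\operatorname{gr}M)$.

Extend scalars and change variables linearly so that $x_1,\dots,x_\delta$ is a system of parameters for $\operatorname{gr}M$. This does not change the ideal $(x_j^q)$. In the derived category, the Koszul complex of $\operatorname{gr}M$ on $x_1^q,\dots,x_\delta^q$ is an iterated extension of $q^\delta$ copies of the one on $x_1,\dots,x_\delta$, which has finite-dimensional homology. Each remaining variable at most doubles the total dimension.

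(c) The Koszul homology of $\operatorname{gr}M$ on $x_1,\dots,x_r$ vanishes in large degrees. By successive approximation, there is $c\geq1$ such that for $j\ge c$ every cycle in $P_i\otimes\mathfrak m^jM$ is a boundary from $P_{i+1}\otimes\mathfrak m^{j-1}M$. So $H_i(H,\mathfrak m^{N+c}M)\to H_i(H,\mathfrak m^NM)$ is zero. Now dualize. ∎

## 4. A uniform finiteness theorem

Normalize $v(p)=1$. Exponents $\epsilon$ are positive rational numbers.

For an $\mathcal O_C$-module $M$, let $\operatorname{rk}M$ be the supremum of the minimal numbers of generators of its finitely generated submodules. Since $\mathcal O_C$ is a valuation ring, a finitely generated submodule of $\mathcal O_C^s$ is free of rank at most $s$. It follows that $\operatorname{rk}$ does not increase on subquotients, is subadditive in extensions, and is additive on direct sums.

For a linear map $f$ put
$$\operatorname{rk}_\epsilon(f)=\operatorname{rk}(p^\epsilon\operatorname{im}f).$$

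**Lemma 4.1.**

(a) *Suppose $f'\alpha=\beta f$, where the kernels and cokernels of $\alpha,\beta$ are killed by $p^e$. Then $\operatorname{rk}_{\epsilon+e}(f')\le\operatorname{rk}_\epsilon(f)$ and $\operatorname{rk}_{\epsilon+e}(f)\le\operatorname{rk}_\epsilon(f')$.*

(b) *Let $f_1,\dots,f_s$ be composable filtered maps between modules whose filtrations have $s$ graded pieces. Then $\operatorname{rk}_{s\epsilon}(f_s\cdots f_1)\le\sum_j\operatorname{rk}_\epsilon(\operatorname{gr}f_j)$.*

*Proof.* (a) We have $p^e\operatorname{im}f'\subset\beta(\operatorname{im}f)\subset\operatorname{im}f'$, and $p^e\operatorname{im}f$ is a quotient of $\beta(\operatorname{im}f)$.

(b) The image of $p^\epsilon\operatorname{im}f_1$ in the top graded piece has rank at most $\operatorname{rk}_\epsilon(\operatorname{gr}f_1)$. The kernel of this projection lies in the next step of the filtration. Apply induction to $f_s\cdots f_2$ on that step. ∎

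Let $\Gamma=\mathbb Z_p^d$, with basis $\gamma_1,\dots,\gamma_d$. The next lemma says that a module invariant under many twists has little cohomology.

**Lemma 4.2.** *Let $h\ge1$, and let $Q$ be a discrete $(\mathcal O_C/p)[\Gamma]$-module with $Q\otimes\chi\cong Q$ for all characters $\chi:\Gamma/p^h\Gamma\to\mathcal O_C^\times$. Then for $\epsilon\le1$,*
$$\operatorname{rk}\big(p^{d\epsilon}H^i(\Gamma,Q)\big)\le(8h/\epsilon)^d\,p^{-hd}\operatorname{rk}Q .$$

*Proof.* Let $\zeta$ be a primitive $p^h$-th root of unity. Put $L=\lceil\epsilon p^h/4h\rceil$ and $f(x)=\prod_{j=0}^{L-1}(x-\zeta^j)$. For $0<t<L$ we have $v(\zeta^t-1)\le2p^{v(t)-h}$. Also $\sum_{0<t<L}p^{v(t)}\le h(L-1)$. Therefore
$$v(f'(\zeta^j))\le 2\sum_{0<t<L}v(\zeta^t-1)\le 4h(L-1)p^{-h}\le\epsilon .$$
By Lagrange interpolation, evaluation at the $L^d$ common zeros of the $f(x_j)$ gives an injection
$$E:=\mathcal O_C[x_1,\dots,x_d]/(f(x_1),\dots,f(x_d))\hookrightarrow E':=\mathcal O_C^{L^d}$$
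with cokernel killed by $p^{d\epsilon}$. So multiplication by $p^{d\epsilon}$ on $E'$ factors through $E$.

Let $x_j$ act on $Q$ by $\gamma_j$, and take $\operatorname{Ext}$ over the polynomial ring. Koszul complexes compute these groups, and also $\Gamma$-cohomology. They show that $\operatorname{Ext}^i(E,Q)$ is a subquotient of $Q^{2^d}$. By the hypothesis on twists, they also give $\operatorname{Ext}^i(E',Q)\cong H^i(\Gamma,Q)^{L^d}$. Hence $L^d\operatorname{rk}(p^{d\epsilon}H^i(\Gamma,Q))\le2^d\operatorname{rk}Q$. ∎

Now let $V$ be a smooth affinoid over $C$ with a *chart*: a map to $\mathbb T^d=\operatorname{Spa}C\langle T_1^{\pm1},\dots,T_d^{\pm1}\rangle$ that is a composite of rational embeddings and finite étale maps. Adjoining $p^k$-th roots of the $T_j$ gives $V_k$. The limit is an affinoid perfectoid $\Gamma$-torsor $V_\infty\to V$. Put
$$A=\mathcal O^+(V_\infty),\qquad R_k=\widehat{\bigoplus}_{a\in\mathbb Z[1/p]^d/p^{-k}\mathbb Z^d}\ \mathcal O^+(V_k)\,T^a .$$

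Let $v$ also denote the spectral valuation. Let $\eta_k$ be the least number such that
$$v\Big(\sum f_aT^a\Big)\le\min_a v(f_a)+\eta_k$$
for all finite sums with $f_a\in\mathcal O(V_k)$ and exponents distinct modulo $p^{-k}\mathbb Z^d$. By [S1, Lemma 4.5], $R_k\subset A\subset R_k[1/p]$, and the $\eta_k$ are finite and tend to $0$. Thus $\lambda A\subset R_k$ whenever $v(\lambda)>\eta_k$.

**Lemma 4.3.** *$\eta_k=O(p^{-k})$.*

*Proof.* It suffices to show that $(p+1)\eta_k<1$ implies $\eta_{k+1}\le\eta_k/p$.

Write $g\in\mathcal O^+(V_{k+1})$ as $\sum g_bT^b$, with $g_b\in\mathcal O(V_k)$ and $b$ running over representatives of $p^{-k-1}\mathbb Z^d/p^{-k}\mathbb Z^d$. Then $v(g_b)\ge-\eta_k$. So $g'=\sum g_b^pT^{pb}$ lies in $\mathcal O(V_k)$ and satisfies $v(g^p-g')\ge1-p\eta_k>\eta_k$.

Let $f=\sum f_aT^a$ be a sum as in the definition of $\eta_{k+1}$, scaled so that $\min v(f_a)=0$. Then $v(f^p-\sum f_a'T^{pa})>\eta_k$. On the other hand $\min v(f'_a)=0$ and the exponents $pa$ are distinct modulo $p^{-k}\mathbb Z^d$, so $v(\sum f'_aT^{pa})\le\eta_k$. Hence $p\,v(f)\le\eta_k$. ∎

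**Proposition 4.4.** *Let $V$ have a chart, and let $U\Subset V$ be a relatively compact rational subset. For each $\epsilon$ there is a constant $c$ with the following property. Let $\mathbb L$ be an $\mathbb F_p$-local system of rank $r$ on $V$ with a filtration $0=\mathbb L_0\subset\dots\subset\mathbb L_N=\mathbb L$ whose graded pieces are constant. Then*
$$\operatorname{rk}_\epsilon\Big(H^i(V,\mathbb L\otimes\mathcal O^+/p)\to H^i(U,\mathbb L\otimes\mathcal O^+/p)\Big)\le c\,r\,(1+\log N)^d .$$

*Proof.* We may assume $\epsilon\le1$. Put $\ell=\lceil c_0N/\epsilon\rceil$ for a large absolute constant $c_0$. Choose $\lambda\in\mathcal O_C^\flat$ of valuation $1/\ell$, and write $\lambda$ also for $\lambda^\sharp\in\mathcal O_C$. Then $A^\flat/\lambda^\ell=A/p$.

Call a map a *near-isomorphism* if its kernel and cokernel are killed by $\lambda^{O(N)}$, with an absolute implied constant. Near-isomorphisms of $\Gamma$-modules induce near-isomorphisms on cohomology. We will modify the restriction map by near-isomorphisms a bounded number of times. If $c_0$ is large enough, Lemma 4.1(a) reduces us to bounding $\operatorname{rk}_{\epsilon/2}$ of the final map.

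By Lemma 4.3 we can choose $k\ge1$ with $k=O(1+\log N)$ such that $\eta_k$ and $v(\zeta_{p^{k+1}}-1)$ are both less than $1/\ell$.

*Step 1: a cocycle close to $1$.* Put $M_j=(\mathbb L_j\otimes\mathcal O^{\flat+})(V_\infty)$. The higher cohomology of $\mathcal O^{\flat+}$ on $V_\infty$ is almost zero, and by dévissage so is that of $\mathbb L_j\otimes\mathcal O^{\flat+}$. We may therefore choose elements $e_{j,s}\in M_j$ lifting $\lambda$ times a basis of $\mathbb L_j/\mathbb L_{j-1}$. Induction on $j$ gives
$$M_j\subset\sum_{j'\le j}\sum_s\lambda^{-(j-j'+1)}A^\flat e_{j',s}.$$
Moreover $(\gamma-1)e_{j,s}\in M_{j-1}$ for $\gamma\in\Gamma$.

It follows that the elements $\lambda^{5j}e_{j,s}$ are a basis of a $\Gamma$-stable free $A^\flat$-submodule of $M_N$ containing $\lambda^{5N+1}M_N$. In this basis $\Gamma$ acts by matrices congruent to $1$ modulo $\lambda^4$. The restrictions of these elements have the same properties on $U_\infty$.

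Reduce modulo $\lambda^\ell$, put $A_U=\mathcal O^+(U_\infty)$, and apply the Cartan–Leray spectral sequence. Up to near-isomorphism, our map is
$$H^i(\Gamma,(A/p)^r)\to H^i(\Gamma,(A_U/p)^r),$$
where both actions are twisted by a continuous cocycle $u:\Gamma\to1+\lambda^4\mathrm M_r(A/p)$.

*Step 2: Tate–Sen descent.* Write $R=R_k=R'\oplus R''$. Here $R'$ is the sum of the terms with $a\in p^{-2k}\mathbb Z^d$, and $R''$ is the completed sum of the others. Both are $\Gamma$-stable, $R'$ is a ring, and $R''$ is an $R'$-module.

On each summand of $R''$, some $\gamma_j^{p^k}$ acts by a root of unity of order at least $p^{k+1}$. So $\lambda$ kills $H^*(\Gamma,R''/\lambda^2)$. For the untwisted differential $\partial$ and $s\ge1$, this gives:

$(*)$ *If a cochain $z$ with values in $\lambda^sR''$ satisfies $\partial z\equiv0\pmod{\lambda^{s+2}}$, then $z\equiv\partial y\pmod{\lambda^{s+1}}$ for a cochain $y$ with values in $\lambda^{s-1}R''$.* (In degree zero, read $\partial y=0$.)

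Since $\lambda A\subset R$, the cocycle $u$ defines a cocycle over $R/\lambda^{\ell-1}$ congruent to $1$ modulo $\lambda^3$. Write it as $1+u'+u''$ according to $R=R'\oplus R''$.

Suppose that $\lambda^s$ divides $u''$, where $3\le s\le\ell-3$. The cocycle relation gives $\partial u''\equiv0\pmod{\lambda^{s+2}}$. Take a matrix $y$ as in $(*)$. Then
$$(1+y)\,u(\gamma)\,(1+\gamma y)^{-1}\equiv1+u'(\gamma)\pmod{\lambda^{s+1}} .$$
Iterating, we may assume that modulo $b=\lambda^{\ell-2}$ the cocycle has values in $1+\lambda^3\mathrm M_r(R'/b)$.

*Step 3: discarding $R''$.* We now have twisted $\Gamma$-modules $P'=(R'/b)^r$ and $P''=(R''/b)^r$. The maps $P'\oplus P''\to(A/b)^r\leftarrow(A/p)^r$ are near-isomorphisms.

The twisted differential is congruent to $\partial$ modulo $\lambda^3$. By $(*)$, a cocycle with values in $\lambda^sP''$, where $1\le s\le\ell-4$, is cohomologous to one with values in $\lambda^{s+1}P''$. Hence $\lambda^2$ kills $H^i(\Gamma,P'')$. Up to near-isomorphism, our map is therefore
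$$H^i(\Gamma,P')\to H^i(\Gamma,(A_U/b)^r).$$

*Step 4: counting.* This map factors through $H^i(\Gamma,Q)$, where $Q$ is the image of $P'$ in $(A_U/b)^r$. With $c_1=\lceil\eta_0\rceil$ we have
$$R'\subset\mathcal O^+(V_{2k})\subset\sum_{a\in p^{-2k}\mathbb Z^d/\mathbb Z^d}p^{-c_1}\mathcal O^+(V)\,T^a .$$
Since $U\Subset V$, the map $\mathcal O(V)\to\mathcal O(U)$ is completely continuous. So the image of $p^{-c_1}\mathcal O^+(V)$ in $\mathcal O(U)/p\mathcal O^+(U)$ has finite rank, say $c_2$. Thus $\operatorname{rk}Q\le c_2\,r\,p^{2kd}$.

Multiplication by the units $T^a$, for $a\in p^{-2k}\mathbb Z^d$, identifies $Q$ with its twists by all characters of $\Gamma/p^{2k}\Gamma$. Apply Lemma 4.2 with $h=2k$ and with $\epsilon/2d$ in place of $\epsilon$. The factor $p^{2kd}$ cancels, and we get the bound $O(rk^d)$. ∎

## 5. Proof of Theorem A

**Lemma 5.1.** *Let $J\subset D^\times$ be a compact open subgroup and $Y\subset\mathcal M/J$ a quasicompact open subset. Some open subgroup of $G$ preserves $Y$ and acts almost trivially on every $H^j(Y,\mathcal O^+/p)$.*

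*Proof.* Put $x=1+p^2$. We first show that the sections $T=1$ and $T=x$ of $Y\times\mathbb T^1\to Y$ induce almost the same map on $H^j(-,\mathcal O^+/p)$.

Let $\widetilde{\mathbb T}$ be the perfectoid torus, with $\gamma T^a=\zeta^aT^a$. Here $\zeta^a$ is a root of unity whose order is the denominator of $a$. There is an almost isomorphism
$$H^j(Y\times\widetilde{\mathbb T},\mathcal O^+/p)\cong\bigoplus_{a\in\mathbb Z[1/p]}H^j(Y,\mathcal O^+/p)\,T^a .$$
This is clear for affinoid perfectoid $Y$, and follows for qcqs $Y$ by descent.

A class on $Y\times\mathbb T^1$ pulls back to a $\gamma$-invariant class $\sum c_aT^a$, so $(\zeta^a-1)c_a=0$. Choose compatible $p$-power roots of $x$. The two specializations of the class are $\sum c_a$ and $\sum x^ac_a$.

For $a\in\mathbb Z$ we have $x^a\equiv1\pmod p$. If $a$ has denominator $p^l>1$, then $v(x^a-1)\ge v(\zeta^a-1)$. Otherwise $x^{ap^l}-1=\prod_{\xi^{p^l}=1}(x^a-\xi)$ would have valuation less than $p/(p-1)\le2$, which is false. So the specializations agree.

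Next let $\mathbb G_s=1+p^s\mathrm M_n(\mathcal O^+)$, a rigid analytic group, and let $f:Y\to\mathbb P^d$ be the étale period map. As diamonds, $Y=\varprojlim_s\mathbb G_s\times Y$. By (I4), for large $s$ the map $(g,y)\mapsto gf(y)$ lifts to a map $\alpha:\mathbb G_s\times Y\to Y$ with $\alpha(1,\cdot)=\mathrm{id}$.

Over $G\cap\mathbb G_s(C)$, the map $\alpha$ and the given action are two lifts along an étale map. They agree on an open set containing $\{1\}\times Y$. By quasicompactness they agree everywhere after enlarging $s$.

Finally, for $g\in G\cap\mathbb G_{s+2}(C)$, the family $1+p^{-2}(T-1)(g-1)$ is a map $\mathbb T^1\to\mathbb G_s$. It equals $1$ at $T=1$ and $g$ at $T=x$. The first part of the proof now applies. ∎

The lemma neither shrinks $Y$ nor loses a fixed power of $p$. It can therefore be used in a dévissage of unbounded length, as follows.

Let $\widetilde V\subset\mathcal M$ be a quasicompact open subset stable under uniform open subgroups $H\subset G$ and $J\subset D^\times$. For a smooth $H$-representation $\tau$ put
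$$E^i_m(\widetilde V,\tau)=H^i\big([\widetilde V/(H\times J_m)],\ \tau\otimes\mathcal O^+/p\big).$$

**Proposition 5.2.** *Assume that $H$ acts almost trivially on $H^*(\widetilde V/J,\mathcal O^+/p)$. For admissible $\pi$ and each $i$, there is $c'$ such that*
$$E_m^i(\widetilde V,\pi[c'p^m])\to E^i_m(\widetilde V,\pi)$$
*is almost surjective for all $m$.*

*Proof.* We work with almost modules. Let $r=\dim J$. The group $B^b=H^b(\widetilde V/J_m,\mathcal O^+/p)$ is the cohomology of $\widetilde V/J$ with coefficients in $\mathcal O^+/p$ tensored with the local system attached to the regular representation of $J/J_m$.

By Lemma 3.1(a), that representation has a filtration with at most $rp^m$ graded pieces, all trivial. So $B^b$ has an $H$-stable filtration of the same length, and $H$ acts trivially on its graded pieces.

Consider the spectral sequence $H^a(H,\tau\otimes B^b)\Rightarrow E^{a+b}_m(\widetilde V,\tau)$. It gives $E^i_m(\widetilde V,\tau)$ a filtration with at most $(i+1)rp^m$ pieces, functorial in $\tau$. Each piece is a functorial subquotient of some $H^a(H,\tau)\otimes\operatorname{gr}B^b$.

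With $c$ as in Lemma 3.1(c), the map $\pi/\pi[N]\to\pi/\pi[N+c]$ induces zero on all these pieces. A composite of $(i+1)rp^m$ such maps thus induces zero on $E^i_m$. So $E^i_m(\widetilde V,\pi)\to E^i_m(\widetilde V,\pi/\pi[c'p^m])$ is zero for $c'=c(i+1)r$. The long exact sequence finishes the proof. ∎

*Proof of Theorem A.* Let $\delta=\operatorname{Dim}\pi$ and $i\le2d$. Call a sequence of maps $(f_m)$ *small* if $\operatorname{rk}_\epsilon(f_m)=O(m^dp^{m\delta})$ for every $\epsilon$. Put $s=2d+1$. Lemma 4.1(b) gives the following principle.

$(**)$ *Suppose $s$ composable maps of first-quadrant spectral sequences, depending on $m$, are each small on the initial terms of total degree at most $2d$. Then their composite is small on the abutment in degrees at most $2d$.*

*Choice of covers.* As in [S1, §5] and [S2, §3], choose finite affinoid covers $(V_\alpha^{(l)})_\alpha$ of $X$, for $0\le l\le s^3$, such that:

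* $\mathcal M/K\to X$ has a section over each $V^{(0)}_\alpha$;
* each finite intersection $V_I^{(l)}$ has a chart;
* $V_I^{(l+1)}\Subset V_I^{(l)}$ is a rational subset.

Such covers exist by compactness. Indeed, by (I1) each rank-one point has a partially proper neighbourhood on which there is a section. We may take it inside a polydisc, and a polydisc is a rational subset of $\mathbb T^d$. Now take nested rational neighbourhoods of the point.

The sections give $K$-torsors $\widetilde V^{(l)}_I\subset\mathcal M$ over the $V_I^{(l)}$, compatibly in $l$. First choose a uniform open subgroup $J\subset D^\times$ preserving these finitely many sets. Then choose a uniform open normal subgroup $H\subset K$ as in Lemma 5.1 for all the spaces $\widetilde V_I^{(l)}/J$.

*Local estimate.* Fix $I$ and omit it from the notation. Put $N=c'p^m$, with $c'$ as in Proposition 5.2. The local system attached to $\pi[N]$ on the affinoid $\widetilde V^{(l)}/H$ has rank $O(p^{m\delta})$, and a filtration with $N$ constant graded pieces. By Proposition 4.4, restriction from $l$ to $l+1$ is small on its cohomology with coefficients in $\mathcal O^+/p$.

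The functor $H^a(J_m,-)$ is a subquotient of a direct sum of a bounded number of copies of the identity functor, so it preserves smallness. By $(**)$ for the Hochschild–Serre spectral sequence of $J_m$, restriction from $l$ to $l+s$ is small on $E^i_m(-,\pi[N])$. By Proposition 5.2, the maps
$$E^i_m(\widetilde V^{(l)},\pi)\to E^i_m(\widetilde V^{(l+s)},\pi)$$
are small as well.

*Gluing.* Apply $(**)$ to the Hochschild–Serre spectral sequence of the fixed finite group $K/H$. It shows that restriction from $l$ to $l+s^2$ is small on $H^i([V_I^{(l)}/J_m],\mathcal F_\pi\otimes\mathcal O^+/p)$. Apply $(**)$ again, to the Čech spectral sequences of the covers. It shows that the identity map of $H^i([X/J_m],\mathcal F_\pi\otimes\mathcal O^+/p)$ is small.

By (I2) and Hochschild–Serre, this module is almost isomorphic to $H^i([X/J_m],\mathcal F_\pi)\otimes\mathcal O_C/p$. Taking $\epsilon=1/2$, we obtain
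$$\dim H^i([X/J_m],\mathcal F_\pi)=O(m^dp^{m\delta}).$$

*Conclusion.* We induct on $i$. Hochschild–Serre gives
$$\dim\mathcal J^i(\pi)^{J_m}\le\dim H^i([X/J_m],\mathcal F_\pi)+\sum_{b<i}\dim H^{i+1-b}(J_m,\mathcal J^b(\pi)).$$
The sum is $O(p^{m\delta})$ by the induction hypothesis and Lemma 3.1(b). So the left side is $O(m^dp^{m\delta})$. Lemma 3.1(a) now gives $\operatorname{Dim}\mathcal J^i(\pi)\le\delta$. ∎

## 6. Proof of Theorem B

The category $\mathrm{Adm}^0(G)$ is stable under subquotients and under the functors $\mathcal S^j$. An open central subgroup and $\mathrm{SL}_n(F)$ generate an open subgroup of $G$. So for $\tau\in\mathrm{Adm}^0(G)$, both $\mathcal J^0(\tau)=\tau^{\mathrm{SL}_n(F)}$ and $\tau_{\mathrm{SL}_n(F)}$ are finite-dimensional.

Suppose $t=\operatorname{Dim}\mathcal J^{2d}(\pi)>0$. The truncation triangle and (I3) give an exact sequence
$$H^{t-2d-1}(\mathcal S\,\tau_{<2d}\mathcal J\pi)\to\mathcal S^t\mathcal J^{2d}\pi\to H^t(\mathcal J\mathcal S\pi).$$
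The left term is built from subquotients of the $\mathcal S^a\mathcal J^b\pi$ with $a\le t-2$. The right term is built from subquotients of the $\mathcal J^a\mathcal S^{t-a}\pi$. These are finite-dimensional for $a=0$, and have $\operatorname{Dim}\le t-a$ for $a\ge1$ by Theorem A.

So both outer terms have $\operatorname{Dim}<t$, whereas the middle term has $\operatorname{Dim}=t$. This contradiction shows that $\mathcal J^{2d}(\pi)$ is finite-dimensional.

In its lowest degree, duality now reads
$$\mathcal J^{2d}(\pi)^*\cong\mathcal J^0\mathcal S^0\pi=(\pi_{\mathrm{SL}_n(F)})^* .$$
The sheaf attached to $\pi_{\mathrm{SL}_n(F)}$ is constant by (I1). Since $\mathcal J^{2d+1}=0$, the natural map
$$\mathcal J^{2d}(\pi)\to\mathcal J^{2d}(\pi_{\mathrm{SL}_n(F)})=\pi_{\mathrm{SL}_n(F)}(-d)$$
is surjective. Both sides have the same finite dimension, so it is an isomorphism. ∎

## 7. Proof of Theorem C

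Now $n=2$. Let $B=TN$ be the upper triangular Borel subgroup. A *principal series* means $\operatorname{Ind}_B^G\chi$ for a non-zero finite-dimensional representation $\chi$ of $T$.

Part (1) follows from (I2), Theorem B and the long exact sequence.

### 7.1. Principal series: proof of (2)

By [JL, §5], $\mathcal J^1(\operatorname{Ind}_B^G\chi)=H^1(\mathcal M/B,\mathbb L)$ for a local system $\mathbb L$ of rank $\dim\chi$.

Let $E/F$ be the unramified quadratic extension. Let $Y$ be the punctured generic fibre, over $C$, of the universal cover of the Lubin–Tate group of $E$. It is a punctured perfectoid disc, hence connected. We use two known facts.

* $\mathcal M/B\cong Y/F^\times$, by Hansen's appendix to [JL].
* Finite étale covers of $Y/E^\times$ are equivalent to finite étale $E$-algebras, by Weinstein [We].

Thus $\mathcal M/B\to Y/E^\times$ is a torsor under the compact group $\Delta=E^\times/F^\times$. Choose open subgroups $\Delta_m\cong\mathbb Z_p^{[F:\mathbb Q_p]}$ shrinking to $1$, and put $Z_m=(\mathcal M/B)/\Delta_m$. The fundamental group of $Z_m$ is the absolute Galois group of an extension $E_m/E$ of degree $[\Delta:\Delta_m]$.

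By (I4), $\mathbb L$ descends to $Z_m$ for large $m$. Tate's local Euler characteristic formula gives
$$\dim H^1(Z_m,\mathbb L)\ge[E_m:\mathbb Q_p]\longrightarrow\infty .$$
The kernel of $H^1(Z_m,\mathbb L)\to H^1(\mathcal M/B,\mathbb L)$ is $H^1(\Delta_m,H^0(\mathcal M/B,\mathbb L))$. Its dimension is at most $[F:\mathbb Q_p]\dim\chi$. This proves (2). ∎

### 7.2. Supersingular representations

**Proposition 7.1.** *Let $p>2$. Let $\pi$ be an infinite-dimensional irreducible admissible representation that is not a subquotient of a principal series. Then $\mathcal J^1(\pi)$ is infinite-dimensional.*

*Proof.* Suppose that $\rho=\mathcal J^1(\pi)$ is finite-dimensional, possibly zero.

*Step 1: two preliminary facts.* First, $\pi_N=0$. Indeed, $\pi_N$ is finitely generated over $T$. If it were non-zero, it would have an irreducible quotient $\chi$, necessarily finite-dimensional, and $\pi$ would embed in $\operatorname{Ind}_B^G\chi$.

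Second, $D^1$ acts trivially on $\rho$. We have $\mathcal S^0\pi=0$, because $\mathcal S^0\pi$ is finite-dimensional and $\pi$ has no non-zero finite-dimensional quotient. Since $\mathcal J\pi=\rho[-1]$, duality gives $\rho^*\cong H^1(\mathcal J\mathcal S\pi)=\mathcal J^0\mathcal S^1\pi$. Now use (I2).

*Step 2: a surface.* Let $P=\mathbb P^1_C$ parametrize the length-one modifications $\mathcal O^2\subset\mathcal E$ at $\infty$. Over $\Omega=P\setminus P(F)$, the bundle $\mathcal E$ is pointwise $\mathcal O(1/2)$. Over $P(F)$ it is $\mathcal O(1)\oplus\mathcal O$.

Let $q:W\to P$ parametrize pairs of length-one modifications at $\infty$,
$$\mathcal O^2\subset\mathcal E\supset\mathcal E' .$$
This is the projectivization of $\mathcal E|_\infty$. It is a convolution Schubert variety, hence a spatial diamond [SW, Lectures 19–20]. The group $G$ acts on $W$ through $\mathcal O^2$. There is an equivariant section $s:P\to W$, given by $\mathcal E'=\mathcal O^2$.

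The locus in $W$ where $\mathcal E'$ is pointwise trivial is open, and the trivializations of $\mathcal E'$ form a $G$-torsor over it [SW, Lecture 22]. Let $\mathcal G$ be the extension by zero of the sheaf attached to this torsor and $\pi$. It is $G$-equivariant, and $s^*\mathcal G$ is the constant sheaf $\pi$. Restriction along $s$ gives a $G$-map
$$\theta:H^2(W,\mathcal G)\to H^2(P,\pi)=\pi .$$

*Step 3: Gysin classes.* Let $\sigma$ be a section of a base change $W_Z\to Z$ of $q$, given by a modification $\mathcal E_\sigma\subset\mathcal E$. Its image is the zero locus of the natural section of the v-line bundle
$$\mathcal L_\sigma=\mathcal Hom\big(\mathcal E_\sigma/\mathcal E(-\infty),\ \mathcal E/\mathcal E'\big).$$
The Kummer sequence gives a first Chern class in $H^2(W_Z,\mathbb F_p)$ with supports in $\sigma(Z)$. Here we use that étale and v-cohomology agree for étale sheaves [S3, §14]. Cup product with this class defines
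$$\sigma_!:H^0(Z,\sigma^*\mathcal G)\to H^2(W_Z,\mathcal G),$$
compatibly with pullback in $Z$.

For $\sigma=s$ we have $s^*\mathcal L_s\cong\mathcal Hom(\mathcal O_P(1),\mathcal O_P(-1))$, of degree $-2$. Hence
$$\theta(s_!w)=-2w\qquad(w\in\pi).\tag{1}$$
We will show that the left side vanishes.

*Step 4: $\theta$ is constant in families on the boundary.* Put $W_\partial=q^{-1}(P(F))$. Let $S$ be a connected perfectoid space over $C$, and pull everything back to $S$.

By (I1), $q^{-1}(\Omega)=(\mathcal M\times X)/D^\times$, and $\mathcal G$ pulls back to $\mathcal F_\pi$ on the factor $X$. By (I4), the stalks of $Rq_*\mathcal G$ on $\Omega\times S$ are the cohomology of $\mathcal F_\pi$ on $X\times\operatorname{Spa}(C',C'^+)$. This does not depend on $C'^+$, because $\mathcal F_\pi$ is overconvergent. It does not depend on $C'$, by (I2).

So on $\Omega\times S$, the complex $Rq_*\mathcal G$ is the sheaf attached to $\rho$ and the $D^\times$-torsor $\mathcal M$, placed in degree $1$. By Step 1 and (I1), this is the constant sheaf $\rho$, with $\mathrm{SL}_2(F)$ acting trivially.

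Let $j:\Omega\hookrightarrow P$, and put $\mathrm{St}=C^\infty(P(F),\mathbb F_p)/\mathbb F_p$. The sequence $0\to j_!\rho\to\rho\to\rho|_{P(F)}\to0$ computes the direct images of $j_!\rho$ on $S$. They are the constant sheaves $\rho\otimes\mathrm{St}$ in degree $1$ and $\rho$ in degree $2$.

Let $\mathcal H$ and $\mathcal H_\partial$ be the second direct images of $\mathcal G$ from $W\times S$ and $W_\partial\times S$ to $S$. Using (I4) for $P(F)\hookrightarrow P$, we obtain an exact sequence of étale sheaves on $S$:
$$\underline{\rho\otimes\mathrm{St}}\to\mathcal H\to\mathcal H_\partial\to\underline\rho .\tag{2}$$
Its stalk at any point of $S(C)$ is the same sequence for $S=\operatorname{Spa}C$.

Restriction along $s$ gives $\theta:\mathcal H\to\underline\pi$. At a $C$-point, the composite $\rho\otimes\mathrm{St}\to\pi$ is $G$-equivariant. It is zero, because $\rho\otimes\mathrm{St}$ is a quotient of $\operatorname{Ind}_B^G\rho$. A map of constant sheaves on a connected space that vanishes at one point is zero. So if $S(C)\ne\emptyset$, the map $\theta$ factors through
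$$\bar\theta:\ker(\mathcal H_\partial\to\underline\rho)\to\underline\pi .$$

We deduce:

$(\dagger)$ *For $\xi\in H^2(W_\partial\times S,\mathcal G)$ and $b,b'\in S(C)$, the class $\xi_b-\xi_{b'}\in H^2(W_\partial,\mathcal G)$ lies in the domain of $\bar\theta$ and is killed by it.*

To see this, subtract from $\xi$ the constant family $\xi_{b'}$. The image of the difference in $\underline\rho$ is constant and vanishes at $b'$, so it is zero. Its image under $\bar\theta$ is then defined, and is zero for the same reason.

*Step 5: deforming the Gysin class.* Let $t\in H^0(\mathcal O(1))$ have divisor $\infty$. Let $x_0\in P(F)$ be the modification $\operatorname{diag}(t,1):\mathcal O^2\to\mathcal O(1)\oplus\mathcal O$, and put $W_0=q^{-1}(x_0)$.

Choose a continuous map $x\mapsto g_x$ from $P(F)$ to $G$ with $g_xx_0=x$. It identifies $W_\partial$ with $\underline{P(F)}\times W_0$, and $\mathcal G|_{W_\partial}$ with the pullback of $\mathcal G|_{W_0}$. Under this identification, $(s_!w)|_{W_\partial}$ is the Gysin class of the locally constant function $x\mapsto g_x^{-1}w$.

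Since $\pi_N=0$, this function is a finite sum of functions
$$\mathbf 1_U\cdot(n_aw'-w'),\qquad n_a=\begin{pmatrix}1&a\\0&1\end{pmatrix},$$
with $U\subset P(F)$ compact open, $a\in F$ and $w'\in\pi$.

Take for $S$ the Banach–Colmez space of sections of $\mathcal O(1)$. It is a perfectoid open disc, hence connected. For $b\in S$, the map
$$\iota_b=\begin{pmatrix}t&b\\0&1\end{pmatrix}:\mathcal O^2\to\mathcal O(1)\oplus\mathcal O$$
is a length-one modification at $\infty$. It defines a section $\sigma$ of $W_\partial\times S\to\underline{P(F)}\times S$, together with a trivialization of $\mathcal E'$ along $\sigma$. This identifies $\sigma^*\mathcal G$ with $\underline\pi$.

Put $\xi=\sigma_!(\mathbf 1_Uw')$. We have $\iota_{at}=\iota_0\circ n_a$. So the section $\sigma$ equals $s$ both at $b=0$ and at $b=at$, and the two trivializations differ by $n_a$. Therefore
$$\xi_{at}-\xi_0=s_!\big(\mathbf 1_U\cdot(n_aw'-w')\big).$$
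By $(\dagger)$, this class is killed by $\bar\theta$. Summing, we get $\theta(s_!w)=0$ for every $w\in\pi$. Since $p>2$ and $\pi\ne0$, this contradicts (1). ∎

### 7.3. Proof of (3)

Let $p>2$. We first show that $\mathcal J^1(\pi)$ is infinite-dimensional for every infinite-dimensional $\pi\in\mathrm{Adm}^0(G)$.

The quotient $\pi/\pi^{\mathrm{SL}_2(F)}$ is non-zero. It has no $\mathrm{SL}_2(F)$-invariants, because that group is perfect. Being admissible, it contains an irreducible subrepresentation. This subrepresentation is infinite-dimensional, since $\mathrm{SL}_2(F)$ acts trivially on every finite-dimensional smooth representation. By Theorem C(1), we may therefore assume that $\pi$ is irreducible.

If $\pi$ is not a subquotient of a principal series, apply Proposition 7.1. Otherwise $\pi$ is a subquotient of $\operatorname{Ind}_B^G\chi$ with $\chi$ irreducible, that is, a character with values in a finite field. By [BL], this induction has finite length and all its infinite-dimensional constituents are isomorphic. The claim then follows from Theorem C(1) and (2).

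Now let $\pi\in\mathrm{Adm}^0(G)$ and $\delta=\operatorname{Dim}\pi$. By Theorem A, it remains to show that $\operatorname{Dim}\mathcal J^1(\pi)\ge\delta$ when $\delta\ge1$.

The functors $\mathcal J^0$ and $\mathcal J^2$ take finite-dimensional values on $\mathrm{Adm}^0(G)$. So (I3) gives
$$\mathcal S^\delta\mathcal J^1\pi\cong\mathcal J^1\mathcal S^\delta\pi$$
modulo finite-dimensional representations. The representation $\mathcal S^\delta\pi$ has Gelfand–Kirillov dimension $\delta\geq1$, so the right side is infinite-dimensional by the claim just proved. Hence $\mathcal S^\delta\mathcal J^1\pi\ne0$, and (I3) gives $\operatorname{Dim}\mathcal J^1(\pi)\ge\delta$. ∎
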